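\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wh}{W_{\mathrm{hom}}}
\newcommand{\Eh}{E_{\mathrm{hom}}}
\newcommand{\qh}{q_{\mathrm{hom}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}
\allowdisplaybreaks[2]

\begin{document}

\title[Convergence rates in nonconvex stochastic homogenization]
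{Convergence rates in stochastic homogenization of nonconvex integral functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantitative theory of nonlinear stochastic homogenization rests on
monotonicity, a structure which is absent in nonlinear elasticity.
We prove convergence rates for vectorial integral functionals of $p$-growth
without any convexity or smallness assumption. On cubes of size $L$ the cell
formula converges at the rate $(\log L)^{-\alpha}$, and so do Dirichlet
problems. A periodic example shows that this is optimal up to the value of
$\alpha$. For semiconcave integrands of quadratic growth, the rate improves to
$L^{-\alpha}$ at every strain at which the homogenized energy is strongly
quasiconvex. For random elastic composites, such strains have density one at
the identity. The results hold under a finite range of dependence or a
spectral gap assumption, and they include periodic media.
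\end{abstract}

\maketitle

\section{Introduction}
Consider a heterogeneous material with energy
\begin{align}
\label{Random}
E_\eps(u)=\int_U W\Big(\frac{x}{\eps},\nabla u\Big)\dd x,
\qquad u\colon U\subset\R^d\to\R^m,
\end{align}
where $\eps\ll1$ is the microscale and $W$ is a stationary random integrand of
$p$-growth (see Subsection~\ref{subsec:assumptions} for the assumptions). We do
not assume that $W(x,\cdot)$ is convex, polyconvex or quasiconvex.

By the work of Braides~\cite{Braides} and M\"uller~\cite{Mueller87} in the
periodic case, and of Messaoudi and Michaille~\cite{MM} in the random case,
$E_\eps$ $\Gamma$-converges to
\begin{align}
\label{Effective}
\Eh(u)=\int_U \Wh(\nabla u)\dd x.
\end{align}
The effective integrand is quasiconvex. With $\square_L:=(0,L)^d$, it is given
by the cell formula
\begin{align}
\label{eq:cell}
\Wh(F)=\lim_{L\to\infty}\big\langle\nu(\square_L,F)\big\rangle,
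\qquad
\nu(V,F):=\inf_{\phi\in W^{1,p}_0(V;\R^m)}\fint_V W(x,F{+}\nabla\phi).
\end{align}
The limit is needed even for periodic $W$, because the material may buckle on
scales larger than the period~\cite{Mueller87}. Its existence follows from
subadditivity, so that every finite cell provides an upper bound for $\Wh(F)$.
The difficulty lies in the lower bound: a pattern which is invisible in
$\square_L$ might lower the energy in a far larger cube. How large does a cell
have to be in order to determine $\Wh$ to a given accuracy?

We prove in the present work that, for every integrand in the class above,
\begin{align}
\label{eq:showcase}
0\le\big\langle\nu(\square_L,F)\big\rangle-\Wh(F)
\lesssim (1+|F|^p)(\log L)^{-\alpha},
\end{align}
together with a corresponding estimate for Dirichlet problems. We also
construct a periodic integrand for which the difference
in~\eqref{eq:showcase} is at least of order $(\log L)^{-6}$. The rate of
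nonconvex homogenization is thus logarithmic in general. For semiconcave
integrands of quadratic growth, we show that slow convergence always comes with
a loss of stability of the \emph{homogenized} material: if $\Wh$ is strongly
quasiconvex at $F$, then~\eqref{eq:showcase} holds with $L^{-\alpha}$ in place
of $(\log L)^{-\alpha}$.

\subsection{Stochastic homogenization in monotone settings}
The qualitative theory for convex functionals is due to Dal Maso and
Modica~\cite{DM}. For the quantitative theory of linear equations we refer to
Gloria and Otto~\cite{GO} and to the monograph~\cite{AKM}. Armstrong and
Smart~\cite{AS} obtained an algebraic rate for uniformly convex functionals, and
Armstrong and Mourrat~\cite{AM} extended it to monotone operators. Optimal rates
under a spectral gap assumption were proved by Fischer and Neukamm~\cite{FN},
and for operators of $p$-growth by Clozeau and Gloria~\cite{CG}. Linearizations
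of all orders and the regularity of the effective law were studied by
Armstrong, Ferguson and Kuusi~\cite{AFK} and, with corrector estimates of
optimal order, by Hensel~\cite{Hensel}. The latter work was our starting point.

Fischer and Neukamm~\cite[Section~2]{FN} name nonlinear elasticity as a major
motivation for this line of research. They describe the monotone case as a
first step towards a quantitative theory for larger deformations. The available
methods do not carry over to that setting. The approach of~\cite{AS} pairs $\nu$
with a convex dual quantity, and a duality gap remains if $\Wh$ is not convex.
The approach of~\cite{FN,Hensel} differentiates the corrector with respect to
the strain and the randomness, which requires a unique corrector and a coercive
linearized operator.

\subsection{Homogenization in nonconvex settings}
Geymonat, M\"uller and Triantafyllidis~\cite{GMT} showed that strong ellipticity
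can be lost under homogenization. In elasticity, the second-order expansion of
$\Wh$ at the identity was identified by M\"uller and Neukamm~\cite{MN} and by
Gloria and Neukamm~\cite{GN}. The quantitative results closest to ours are
those of Neukamm and Sch\"affner~\cite{NS} for regular periodic composites and
of Neukamm, Sch\"affner and Varga~\cite{NSV} for random laminates. Both concern
small strains, for which the problem is reduced to a convex one. Beyond such
reductions, we know of no earlier rate in~\eqref{eq:cell} for a general class of
nonconvex vectorial integrands, even in the periodic case.

That incompatible wells may cause slow convergence is known from the theory of
microstructure. For the Tartar square, Chipot~\cite{Chipot} gave a finite
element construction whose energy decays more slowly than any power of the mesh
size. R\"uland and Tribuzio~\cite{RT} proved a lower bound of the form
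$\exp(-C|\log\eps|^{1/2+})$ for the singularly perturbed problem.

\subsection{Assumptions and setting}
\label{subsec:assumptions}
We begin with the deterministic requirements. The first two are the standard
conditions of the qualitative theory.

\begin{assumption}[Integrands]
Let $d\ge2$, $m\ge1$, $p\in(1,\infty)$ and $\Lambda\ge1$. The map
$W\colon\R^d\times\R^{m\times d}\to[0,\infty)$ is measurable, and for all
$x,F,G$:
\begin{itemize}
\item[(A1)] $\Lambda^{-1}|F|^p-\Lambda\le W(x,F)\le\Lambda(1+|F|^p)$.
\item[(A2)] $|W(x,F)-W(x,G)|\le\Lambda(1+|F|+|G|)^{p-1}|F-G|$.
\end{itemize}
For the algebraic rates only, we add a one-sided bound on second derivatives:
\begin{itemize}
\item[(A3)] $p=2$, and $F\mapsto W(x,F)-\Lambda|F|^2$ is concave for all $x$.
\end{itemize}
\end{assumption}

For a Borel set $V\subset\R^d$, let $\mathcal F(V)$ be the $\sigma$-algebra
generated by the maps $W\mapsto\int_{V'}W(x,F)\dd x$, with $V'\subset V$ bounded
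and Borel and $F\in\R^{m\times d}$.

\begin{assumption}[Stationarity and quantified ergodicity]
The integrand is sampled from a probability measure $\Prob$ on
$\mathcal F(\R^d)$, with expectation $\langle\cdot\rangle$, such that:
\begin{itemize}
\item[(P1)] $\Prob$ is invariant under translations by $\Z^d$.
\item[(P2)] $\mathcal F(V)$ and $\mathcal F(V')$ are independent if
$\dist(V,V')\ge1$.
\end{itemize}
\end{assumption}

Conditions (A1), (A2), (P1) and (P2) are in force throughout. One may replace
(P2) by the spectral gap inequality used in~\cite{FN,Hensel}; see
Remark~\ref{rem:SG}.

\subsection{Example}
Every deterministic $\Z^d$-periodic integrand satisfies (P1) and (P2). For a
random example, let $\mathcal K\subset\R^{m\times d}$ be compact and let $a$ be
an i.i.d.\ random checkerboard with values in a compact subset of $(0,\infty)$.
Then $W(x,F)=a(x)\dist^2(F,\mathcal K)$ satisfies (A1)--(A3), and (P1)--(P2)
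hold if the cells have side length $1/d$. The choice $\mathcal K=SO(d)$
describes an elastic composite, and a union of several wells describes a solid
with several phases.

\subsection{Notation}
All cubes are open and axis-parallel. A \emph{lattice cube} has its vertices in
$\Z^d$. We write $Q_r(x)$ for the cube of side length $r$ centered at $x$, and
\begin{align*}
u_r(x):=\fint_{Q_r(x)}u,\qquad U_r:=\{x\colon Q_r(x)\subset U\},\qquad
\zeta_r:=\min\{1,r^{-1}\dist(\cdot,\R^d\setminus U)\}.
\end{align*}
The definition of $\nu(V,G)$ in~\eqref{eq:cell} is also used for fields
$G\in L^p(V;\R^{m\times d})$. The same quantity for the integrand
$W(\cdot/\eps,\cdot)$ is denoted by $\nu_\eps$. An \emph{$\eta$-minimizer} is a
competitor whose energy exceeds the infimum by at most $\eta$. Functions with
zero boundary values are extended by zero, and $\T^d:=\R^d/\Z^d$. Unless stated
otherwise, constants $c,C$ and exponents depend only on $(d,m,p,\Lambda)$.

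\subsection{Structure of the paper}
Section~\ref{sec:main} states the main results. Section~\ref{sec:strategy}
explains the strategy and formulates the auxiliary results, and
Section~\ref{sec:proofs} contains all proofs. Four classical tools are recorded
in Appendix~\ref{app:tools}.

\section{Main results}\label{sec:main}

\subsection{A universal rate of convergence}
The first two theorems require nothing of $W(x,\cdot)$ beyond growth and
continuity.

\begin{theorem}[Rate for the cell formula]
\label{theo:cell}
There exist $\alpha>0$ and $C<\infty$ such that for all integers $L\ge2$ and
all $F\in\R^{m\times d}$
\begin{align*}
0\le\big\langle\nu(\square_L,F)\big\rangle-\Wh(F)
\le C(1+|F|^p)(\log L)^{-\alpha}.
\end{align*}
\end{theorem}

The random fluctuations of $\nu(\square_L,F)$ are algebraically small; see
Lemma~\ref{lem:conc}.

\begin{theorem}[Rate for Dirichlet problems]
\label{theo:dirichlet}
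Let $U$ be a bounded Lipschitz domain and let $s\in(0,d)$. There exist
$\alpha>0$ and $C<\infty$, depending also on $(U,s)$, and for every
$\eps\in(0,\frac12)$ an event $\Omega_\eps$ with
$\Prob[\Omega_\eps]\ge1-C\exp(-\eps^{-s})$, on which the following holds. For
every $u_0\colon\R^d\to\R^m$ with $|\nabla u_0|\le1$,
\begin{align*}
\Big|\inf_{u_0+W^{1,p}_0(U)}E_\eps-\inf_{u_0+W^{1,p}_0(U)}\Eh\Big|
\le C|\log\eps|^{-\alpha}.
\end{align*}
Moreover, let $u$ be an $\eta$-minimizer of one of the two problems, and put
$\eta':=C(\eta+|\log\eps|^{-\alpha})$. Then the other problem has an
$\eta'$-minimizer $v$ with $\int_U|u-v|^p\le\eta'$.
\end{theorem}

\subsection{Optimality of the logarithmic rate}
The logarithm cannot be avoided.

\begin{theorem}[Lower bound]
\label{theo:lower}
Let $d\ge2$ and $m=11$. There exist $\Lambda$, a $\Z^d$-periodic integrand
satisfying (A1)--(A3), a matrix $F_0$ and $c>0$ such that for all integers
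$L\ge2$
\begin{align*}
\nu(\square_L,F_0)-\Wh(F_0)\ge c(\log L)^{-6}.
\end{align*}
\end{theorem}

We do not determine the optimal power of the logarithm.

\subsection{Algebraic rates under macroscopic stability}
The following condition concerns the homogenized material only. Its first part
is strong quasiconvexity in the sense of Evans~\cite{Evans}, required at a
single point.

\begin{definition}[Stability]
Let $p=2$ and $\kappa\in(0,1]$. A strain $F$ is \emph{$\kappa$-stable} if
\begin{align*}
\int_{\R^d}\big(\Wh(F{+}\nabla\phi)-\Wh(F)\big)\ge\kappa\int_{\R^d}|\nabla\phi|^2
\quad\text{for all }\phi\in C^\infty_{\mathrm{cpt}}(\R^d;\R^m).
\end{align*}
A map $\bar u$ is \emph{$\kappa$-stable on $U$} if
$\Eh(\bar u{+}\phi)\ge\Eh(\bar u)+\kappa\int_U|\nabla\phi|^2$ for all
$\phi\in H^1_0(U;\R^m)$.
\end{definition}

\begin{theorem}[Stability implies an algebraic rate]
\label{theo:stable}
Assume (A3) and let $\kappa\in(0,1]$.
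\begin{itemize}
\item[(i)] There exist $\alpha>0$ and $C<\infty$, depending also on $\kappa$,
such that for every $\kappa$-stable strain $F$ and all $L\in\N$
\begin{align*}
0\le\big\langle\nu(\square_L,F)\big\rangle-\Wh(F)\le C(1+|F|^2)L^{-\alpha}.
\end{align*}
\item[(ii)] Let $U$, $s$ and $\Omega_\eps$ be as in
Theorem~\ref{theo:dirichlet}. Let $\bar u\in C^2(\R^d;\R^m)$ be $\kappa$-stable
on $U$ with $|\nabla\bar u|,|\nabla^2\bar u|\le1$. On $\Omega_\eps$, every
$\eta$-minimizer $u$ of $E_\eps$ in $\bar u+H^1_0(U)$ satisfies
\begin{align*}
|E_\eps(u)-\Eh(\bar u)|+\int_U|u-\bar u|^2\le C(\eps^\alpha+\eta),
\end{align*}
with $\alpha>0$ and $C<\infty$ depending also on $(\kappa,U,s)$.
\end{itemize}
\end{theorem}

For a uniformly convex integrand all strains are stable, and one recovers a
result of the type proved in~\cite{AS}. Theorem~\ref{theo:stable} also allows
for microscopic buckling and for non-uniqueness of microscopic minimizers.

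\subsection{Application to nonlinear elasticity}
For elastic composites, most strains near the identity $I$ are stable. No
spatial regularity and no laminate structure is needed.

\begin{theorem}[Stable strains in elasticity]
\label{theo:elasticity}
Let $m=d$ and assume (A3). Assume that for all $x$ we have $W(x,I)=0$,
$W(x,\cdot)\ge\Lambda^{-1}\dist^2(\cdot,SO(d))$, and
$\|W(x,\cdot)\|_{C^3(B_{1/\Lambda}(I))}\le\Lambda$. Then there exist
$\kappa,\alpha>0$ and $C<\infty$ such that for all $t\in(0,1]$
\begin{align*}
\big|\{F\in B_t(I)\colon F\text{ is not $\kappa$-stable}\}\big|
\le Ct^\alpha|B_t(I)|.
\end{align*}
In particular, the cell formula converges at an algebraic rate on a set of
strains which has density one at $I$.
\end{theorem}

As in the qualitative theory cited above, the upper bound in (A1) excludes
energies which blow up as $\det F\to0$.

\section{Outline of strategy}\label{sec:strategy}
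We use three elementary properties of $\nu$. By (A1), (A2) and H\"older's
inequality, and with $\|G\|:=(\fint_V|G|^p)^{1/p}$,
\begin{align}
\label{eq:nuLip}
|\nu(V,G)-\nu(V,G')|\le C(1+\|G\|+\|G'\|)^{p-1}\|G-G'\|.
\end{align}
Extending competitors by zero gives, for $V\subset V'$,
\begin{align}
\label{eq:nuIncl}
\nu(V',F)\le\nu(V,F)+C(1+|F|^p)\frac{|V'\setminus V|}{|V'|}.
\end{align}
Finally, let $Q,Q'$ be cubes of side lengths $1\le\ell\le L$. Disjoint integer
translates of $Q$ fill $Q'$ up to a fraction $C(\frac1\ell+\frac\ell L)$.
Gluing competitors, we obtain
\begin{align}
\label{eq:nuMono}
\langle\nu(Q',F)\rangle\le\langle\nu(Q,F)\rangle
+C(1+|F|^p)\Big(\frac1\ell+\frac\ell L\Big).
\end{align}
There is no error term for lattice cubes with $L\in\ell\N$. This gives the
lower bounds in Theorems~\ref{theo:cell} and~\ref{theo:stable}(i). Note also
that $\Wh$ satisfies (A1) and (A2) with a larger constant.

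All assumptions, and $\kappa$-stability, are preserved when $W$ is replaced by
$t^{-p}W(x,t\,\cdot)$ and $F$ by $F/t$, where $t\ge1$. In estimates for a single
strain we may therefore assume $|F|\le1$.

\subsection{Reduction to bounded gradients}
Almost minimizers can be made Lipschitz at a polynomial cost. This is a form of
the higher integrability of Giaquinta and Giusti~\cite{GG}. We derive it by
Lipschitz truncation, in the spirit of Lewis~\cite{Lewis}.

\begin{lemma}[Truncation]
\label{lem:trunc}
Let $V$ be a bounded Lipschitz domain. There exist $\delta\in(0,1]$ and
$C<\infty$, depending also on $V$ but invariant under its translations and
dilations, with the following property. Let $|G|\le1$ and $M\ge1$, and let
$\phi$ be an $\eta$-minimizer for $\nu(V,G)$. Then there is a
$C(M^{-\delta}+\eta)$-minimizer $\phi'$ with
\begin{align*}
|\nabla\phi'|\le M,\qquad
\fint_V|\nabla\phi-\nabla\phi'|^p\le C(M^{-\delta}+\eta).
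\end{align*}
\end{lemma}

The energy of a Lipschitz competitor depends little on any small region. This
yields concentration, and it is the only place where (P2) is used.

\begin{lemma}[Concentration]
\label{lem:conc}
For a cube $Q$ of side length $\ell\ge1$, let
\begin{align*}
X_Q:=\sup_F\,(1+|F|)^{-p-1}\big|\nu(Q,F)-\langle\nu(Q,F)\rangle\big|.
\end{align*}
For every $s\in(0,d)$ there exist $\beta\in(0,1)$ and $C<\infty$, depending also
on $s$, such that $\Prob[X_Q>C\ell^{-\beta}]\le C\exp(-\ell^s)$. In particular,
$\langle X_Q\rangle\le C\ell^{-\beta}$.
\end{lemma}

\subsection{Coarse-graining and a finite-size criterion for quasiconvexity}
A Lipschitz map is nearly affine on most scales. On such a scale, its energy is
bounded from below by cell energies. The lemma combines De Giorgi's cutoff
argument with a square function estimate of Dorronsoro's type~\cite{Dorronsoro}.

\begin{lemma}[Coarse-graining at a good scale]
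\label{lem:coarse}
Let $U$ be a bounded Lipschitz domain, $M\ge1$, $r_0>0$ and $N\in\N$. For every
$u\colon\R^d\to\R^m$ with $|\nabla u|\le M$ there is
$r\in\{2r_0,4r_0,\ldots,2^Nr_0\}$ such that
\begin{align*}
\int_{U_r}\nu\big(Q_r(x),\nabla u_r(x)\big)\dd x
\le\int_UW(x,\nabla u)+CM^pN^{-\frac1{2p+2}}|U|.
\end{align*}
The constant depends also on $U$, but is invariant under its dilations.
\end{lemma}

The functions $\langle\nu(\square_\ell,\cdot)\rangle$ decrease along dyadic
scales, so there is a long range of scales over which they hardly change. Let
$g$ be the function at the beginning of this range. Then $g$ is almost
quasiconvex when tested with patterns that fit into the range. The heart of
Theorem~\ref{theo:cell} is that $g$ is then almost quasiconvex for \emph{all}
patterns, however many scales they involve.

\begin{proposition}[Finite-size criterion for quasiconvexity]
\label{prop:criterion}
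Let $g\colon\R^{m\times d}\to\R$ satisfy
$|g(F)-g(G)|\le C_0(1+|F|+|G|)^{p-1}|F-G|$. There exists $C_1=C_1(d,m,p,C_0)$
such that the following holds for $M\ge C_1$, integers $N\ge M^{C_1}$ and
$K:=2^N$. Assume that
\begin{align}
\label{eq:critHyp}
\int_{\T^d}g(F{+}\nabla\Phi)\ge g(F)
-\frac1N\int_{\T^d}\big(1+|\nabla\Phi|^p+K^{-p}|\nabla^2\Phi|^p\big)
\end{align}
for all $|F|\le M^2$ and all $\Phi\in C^\infty(\T^d;\R^m)$. Then
\begin{align}
\label{eq:critConcl}
\int_{\T^d}g(F{+}\nabla\phi)\ge g(F)-\frac1M
\end{align}
for all $|F|\le M$ and all $\phi\colon\T^d\to\R^m$ with $|\nabla\phi|\le M$.
\end{proposition}

One cannot simply iterate~\eqref{eq:critHyp} over frequency bands, because the
additive errors would accumulate. We first superpose independent random
translates of a test function and use Lindeberg's telescoping argument. This
turns the additive error into one proportional to the energy of the test
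function. Errors of this kind can be summed over all bands by orthogonality.

\subsection{Hole filling in frequency space}
The error in Lemma~\ref{lem:coarse} is a small power of the energy which $u$
carries near the scale $r$. For almost minimizers, and under (A3), the error is
\emph{linear} in this energy. The reason is that the modifications needed in the
cubes $Q_r(x)$, averaged over $x$, form a gradient field, so that their
first-order contribution vanishes by minimality. Stability then bounds the
energy of all larger scales by the energy near the scale $r$. A hole filling
argument gives algebraic decay. This replaces the flatness estimate for
minimizers which is obtained by convex duality in~\cite{AS}.

\begin{proposition}[Deterministic estimate near a stable map]
\label{prop:stable}
Assume (A3), and let $U$ and $\bar u$ be as in Theorem~\ref{theo:stable}(ii).
There exist $\alpha_0>0$ and $C<\infty$, depending also on $(\kappa,U)$, with the
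following property. Fix a realization of $W$, numbers $\eps>0$, $M\ge1$,
$J\in\N$, and scales $r_j=2^jr_0$ with $0<r_J\le1$. Define
$I_\eps:=\inf_{\bar u+H^1_0(U)}E_\eps$ and
\begin{align*}
Y&:=\sum_{j=1}^J\int_{U_{r_j}}\sup_{|G|\le M+1}
\big(\Wh(G)-\nu_\eps(Q_{r_j}(x),G)\big)_+\dd x,\\
\Theta&:=2^{-\alpha_0J}+M^{-\delta}+M^2r_J+Y+\big(I_\eps-\Eh(\bar u)\big)_+.
\end{align*}
Then
\begin{align}
\label{eq:stableConcl}
\Eh(\bar u)\le I_\eps+C\Theta,\qquad
\int_{U_{r_J}}\nu_\eps\big(Q_{r_J}(x),\nabla\bar u(x)\big)\dd x\le I_\eps+C\Theta,
\end{align}
and every $\eta$-minimizer $u$ satisfies $\int_U|u-\bar u|^2\le C(\Theta+\eta)$.
\end{proposition}

\subsection{The counterexample}
For Theorem~\ref{theo:lower} we use a set of wells whose relaxation requires
infinitely many small lamination steps. Laminates of order $N$ leave a defect
which is only polynomially small in $N$, whereas it is exponentially small for
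the Tartar square. Auxiliary components penalize oscillations below the unit
scale, so that only about $\log L$ steps fit into $\square_L$.

The function $h$ in the construction is a superposition of the separately convex
functions $(a-t)_+(b-t)_+$, cf.\ \v{S}ver\'ak~\cite{Sverak}. Its slowly converging
laminates are modeled on the communication protocol for the AND function
in~\cite{BGPW}. The passage from almost diagonal gradients to dyadic averages
follows an idea of M\"uller~\cite{Mueller99}.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:trunc} {\normalfont(Truncation)}}
We may assume $|V|=1$. Let $h$ be the maximal function of $|\nabla\phi|$. For
$t\ge1$, let $\phi_t$ be the truncation from (T1), and put
\begin{align*}
V^t:=V\cap\{h>t\},\qquad H(t):=\int_{V^t}h^p.
\end{align*}
By (A1), replacing $\phi$ by $\phi_t$ changes the energy by at most
$Ct^p|V^t|-c\int_{V^t}|\nabla\phi|^p$. This change is at least $-\eta$, whence
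$\int_{V^t}|\nabla\phi|^p\le C(t^p|V^t|+\eta)$.

On $\{h>2t\}$, the function $h$ is at most twice the maximal function of
$|\nabla\phi|1_{\{|\nabla\phi|>t\}}$. Since $|\nabla\phi|\le h$ almost
everywhere, the maximal theorem gives for every $A\ge2$
\begin{align*}
H(At)\le C\big(t^p|V^t|+\eta\big)
\le C\big(H(t)-H(At)\big)+CA^{-p}H(At)+C\eta.
\end{align*}
Fix $A$ with $CA^{-p}\le\frac12$. Then $H(At)\le\theta H(t)+C\eta$ for some
$\theta<1$. As $H(1)\le C(1+\eta)$, iteration yields
$H(t)\le C(t^{-\delta}+\eta)$. Both the increase in energy and
$\int_V|\nabla\phi-\nabla\phi_t|^p$ are bounded by $CH(t)$. We take
$\phi':=\phi_t$ with $t=M/C_V$ if $M\ge C_V$, and $\phi':=0$ otherwise. \qed

\subsection{Proof of Lemma~\ref{lem:conc} {\normalfont(Concentration)}}
Since $X_Q\le C$, we may assume that $\ell$ is large. First fix one strain, with
$|F|\le1$ by scaling. For a small $b>0$ let $M:=\ell^{b/(2p)}$. Let $\nu^M$ be
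the infimum in~\eqref{eq:cell} restricted to $|\nabla\phi|\le M$. By
Lemma~\ref{lem:trunc}, $|\nu^M-\nu(Q,F)|\le CM^{-\delta}$.

Divide $Q$ into $n^d$ equal cubes, where $n:=\lceil\ell^{1-b}\rceil$, and remove
from each a boundary layer of width $\frac12$. Setting $W=0$ on the layers
changes $\nu^M$ by at most $CM^p\ell^{-b}=C\ell^{-b/2}$. By (P2), the resulting
variable is a function of $n^d$ independent blocks. Changing one block changes
it by at most $CM^pn^{-d}$. By (T2), it deviates from its mean by more than
$\ell^{-b}$ with probability at most $2\exp(-c\ell^{d(1-b)-3b})$. We choose $b$
with $d(1-b)-3b>s$.

To pass to the supremum, take a union bound over a net of mesh $1/\ell$ in
$\{|F|\le\ell\}$, which has at most $\ell^C$ points, and use~\eqref{eq:nuLip}.
Strains with $|F|>\ell$ contribute at most $C/\ell$ to $X_Q$. \qed

\begin{remark}[Spectral gap]
\label{rem:SG}
Let $W(x,F)=\widetilde W(\omega(x),F)$, where $\widetilde W$ is Lipschitz in
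$\omega$ with constant $\Lambda(1+|F|^p)$. Let $\omega$ be stationary and satisfy
the spectral gap inequality of \cite[Assumption~2]{Hensel}. The functional
derivative of $\nu^M$ is bounded by $CM^p\ell^{-d}$ and vanishes at distance
larger than $1$ from $Q$. The moment form of the inequality
\cite[Lemma~1]{Hensel} then gives
$\langle|\nu^M-\langle\nu^M\rangle|^{q}\rangle^{1/q}\le CqM^p\ell^{-d/2}$ for all
$q\ge2$. Hence Lemma~\ref{lem:conc}, and with it all our upper bounds, hold in
this setting for $s\in(0,\frac d2)$. The constants then depend also on the
spectral gap.
\end{remark}

\subsection{Proof of Lemma~\ref{lem:coarse}
{\normalfont(Coarse-graining at a good scale)}}
Only the values of $u$ on $U$ matter. After subtracting a constant and modifying
$u$ outside $U$, we may assume that $u$ has compact support and
$\int_{\R^d}|\nabla u|^2\le CM^2|U|$. Let
\begin{align*}
e_{r,x}(y):=u(y)-u_r(x)-\nabla u_r(x)(y-x).
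\end{align*}
By Plancherel's theorem,
\begin{align*}
\int_{\R^d}\fint_{Q_r(x)}\frac{|e_{r,x}|^2}{r^2}\dd x
\le C\int_{\R^d}\min\big\{(r|k|)^2,(r|k|)^{-2}\big\}|\widehat{\nabla u}(k)|^2\dd k.
\end{align*}
Here we use Taylor's formula for $r|k|\le1$. For $r|k|\ge1$ we use that the
Fourier multiplier of $u\mapsto u_r$ is bounded by $C/(r|k|)$. The sum of the
right hand side over all dyadic scales is at most $CM^2|U|$. Hence it is at most
$CM^2|U|/N$ for one of the $N$ scales $r$, which we now fix.

Let $\theta\in(0,1]$ and $x\in U_r$. Choose a cutoff $\chi$ which vanishes on
$\partial Q_r(x)$, equals $1$ outside a boundary layer of relative volume
$C\theta$, and satisfies $|\nabla\chi|\le C/(\theta r)$. We use $\chi e_{r,x}$ as
a competitor. Outside the layer, $\nabla u_r(x)+\nabla(\chi e_{r,x})=\nabla u$.
Since $|e_{r,x}|\le CMr$ on $Q_r(x)$, we obtain
\begin{align*}
\nu\big(Q_r(x),\nabla u_r(x)\big)\le\fint_{Q_r(x)}W(\cdot,\nabla u)
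+CM^p\theta+CM^{p-1}\theta^{-p}\fint_{Q_r(x)}\frac{|e_{r,x}|}{r}.
\end{align*}
Integrate over $U_r$, and use $W\ge0$ and the Cauchy--Schwarz inequality. The
error is at most $CM^p(\theta+\theta^{-p}N^{-1/2})|U|$. We take
$\theta:=N^{-1/(2p+2)}$. \qed

\subsection{Proof of Proposition~\ref{prop:criterion}
{\normalfont(Finite-size criterion for quasiconvexity)}}
In this proof, constants depend on $(d,m,p,C_0)$. We replace $g$ by its
mollification at scale $M^{-p-1}$. This changes $g$ by at most $CM^{-2}$ on
$\{|F|\le2M\}$, and~\eqref{eq:critHyp} remains valid for $|F|\le M^2-1$. It
therefore suffices to prove~\eqref{eq:critConcl} with error $CM^{-2}$. The new
function satisfies
\begin{align}
\label{eq:gDer}
|D^2g(F)|+|D^3g(F)|\le M^C(1+|F|)^{p-1}.
\end{align}
We abbreviate $g(F\,|\,B):=g(F{+}B)-g(F)-Dg(F):B$.

\textit{Step 1: (From an additive to a relative error)}
Let $A\ge M^2$ and $|F|\le M^2-1$. Let $\psi\in C^\infty(\T^d;\R^m)$ satisfy
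$|\nabla\psi|+K^{-1}|\nabla^2\psi|\le A$. We claim that
\begin{align}
\label{eq:relative}
\int_{\T^d}g(F\,|\,\nabla\psi)\ge-A^CN^{-\frac13}\sigma,\qquad
\sigma:=\int_{\T^d}\big(|\nabla\psi|^2+K^{-2}|\nabla^2\psi|^2\big).
\end{align}

Put $\lambda:=N^{-1/3}$. By~\eqref{eq:critHyp}, the left hand side is at least
$-CA^p\lambda^3$. This proves the claim if $\sigma\ge\lambda^2$, and the case
$\sigma=0$ is trivial. Otherwise let $n:=\lfloor\lambda^2/\sigma\rfloor$, so that
$\lambda^2/2\le n\sigma\le\lambda^2$. Let $Z_1,\ldots,Z_n$ be independent and
uniformly distributed on $\T^d$, with expectation $\mathbb E$, and define
\begin{align*}
\Phi:=\sum_{i=1}^n\psi(\cdot+Z_i).
\end{align*}
For fixed $x$, the matrices $B_i:=\nabla\psi(x+Z_i)$ are independent and
centered, and their law does not depend on $x$. Their partial sums $S_i$, with
$S_0:=0$, satisfy $\mathbb E|S_i|^2\le\lambda^2\le1$. By (T3), also
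$\mathbb E|S_i|^q\le C_qA^q$ for every $q\ge2$. The same bounds hold for
$K^{-1}\nabla^2\Phi(x)$. Taking the expectation of~\eqref{eq:critHyp}, we get
\begin{align*}
-CA^p\lambda^3\le\mathbb E\,g(F{+}S_n)-g(F)
=\sum_{i=1}^n\mathbb E\,g(F{+}S_{i-1}\,|\,B_i).
\end{align*}
The first-order terms vanish by independence. By~\eqref{eq:gDer},
\begin{align*}
\big|g(F{+}S_{i-1}\,|\,B_i)-g(F\,|\,B_i)\big|
\le A^C(1+|S_{i-1}|)^{p-1}|S_{i-1}||B_i|^2.
\end{align*}
By independence and the Cauchy--Schwarz inequality, the right hand side has
expectation at most $A^C\lambda\sigma$. Therefore
\begin{align*}
-CA^p\lambda^3\le n\int_{\T^d}g(F\,|\,\nabla\psi)+A^C\lambda n\sigma.
\end{align*}
We divide by $n$ and use $\lambda^2/n\le2\sigma$ to obtain~\eqref{eq:relative}.

\textit{Step 2: (Decomposition into frequency bands)}
Let $F$ and $\phi$ be as in~\eqref{eq:critConcl}. We regard functions on $\T^d$
as periodic functions on $\R^d$, and $\|\cdot\|$ denotes the norm of
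$L^2(\T^d)$. Fix a smooth radial function $\varrho\colon\R^d\to[0,1]$ with
$\varrho=1$ on $B_1$ and $\varrho=0$ outside $B_2$. For $j\in\Z$, let $P_j$ be
the Fourier multiplier $\varrho(2^{-j}k)$, and set
\begin{gather*}
G_j:=F+\nabla P_j\phi,\qquad w_j:=P_{j+N}\phi-P_j\phi,\\
a_j:=2^{-j}\|\nabla G_j\|+2^j\|w_j\|,\qquad b_j:=\|\nabla w_j\|.
\end{gather*}
The kernel of $P_0$ is a Schwartz function of integral one. Hence
\begin{align}
\label{eq:supBounds}
|G_j|+2^j|w_j|+|\nabla w_j|+2^{-j}K^{-1}|\nabla^2w_j|\le CM.
\end{align}
The frequencies of $G_j$ lie in $\{|k|\le2^{j+1}\}$, and those of $w_j$ in
$\{2^j\le|k|\le2^{j+1}K\}$. By Plancherel's theorem,
\begin{align}
\label{eq:sums}
2^{-j}K^{-1}\|\nabla^2w_j\|\le Cb_j,\qquad
\sum_{j\in\Z}a_j^2\le CM^2,\qquad\sum_{j\in\Z}b_j^2\le CNM^2.
\end{align}

\textit{Step 3: (Estimate for one band)}
Let $I_j:=\int_{\T^d}g(G_j)$. We claim that for every $\theta\in(0,1)$
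\begin{align}
\label{eq:band}
I_{j+N}-I_j\ge-M^C\theta\,b_j^2-(M/\theta)^C\big(a_j^2+N^{-\frac13}b_j^2\big).
\end{align}
We drop the index $j$ and put $r:=2^{-j}$. Then
\begin{align*}
I_{j+N}-I_j=\int_{\T^d}Dg(G):\nabla w
+\int_{\T^d}\fint_{Q_r(x)}g\big(G(y)\,|\,\nabla w(y)\big)\dd y\dd x.
\end{align*}
After an integration by parts, the first term is bounded in absolute value by
$M^C\|\nabla G\|\|w\|\le M^Ca^2$. For arguments of size at most $CM$ we have
$|g(G\,|\,B)-g(G'\,|\,B)|\le M^C|G-G'||B|$. Replacing $G(y)$ by $G(x)$ in the
second term therefore costs at most $M^Cab\le M^C(\theta b^2+a^2/\theta)$.

Next let $\chi\in C^\infty_{\mathrm{cpt}}(Q_1(0);[0,1])$ equal $1$ outside a
boundary layer of volume $C\theta$, with $|\nabla^i\chi|\le C\theta^{-i}$ for
$i=1,2$. Put $\chi_x:=\chi((\cdot-x)/r)$. Replacing $\nabla w$ by
$\nabla(\chi_xw)$ changes the integrand only in the boundary layer of $Q_r(x)$.
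By~\eqref{eq:gDer} and~\eqref{eq:supBounds}, both integrands are bounded there
in absolute value by
\begin{align*}
M^C|\nabla w|^2+(M/\theta)^Cr^{-2}|w|^2.
\end{align*}
After averaging over $x$, this replacement costs at most
$M^C\theta b^2+(M/\theta)^Ca^2$.

Finally, we apply~\eqref{eq:relative} at the strain $G(x)$ to the periodic
extension of $z\mapsto r^{-1}\chi(z)w(x+rz)$, $z\in Q_1(0)$.
By~\eqref{eq:supBounds}, we have $|G(x)|\le M^2-1$ and may take
$A=CM^2\theta^{-2}$. By~\eqref{eq:sums}, the integral over $x$ of the
corresponding $\sigma$ is at most $C\theta^{-4}(a^2+b^2)$. This
proves~\eqref{eq:band}.

\textit{Step 4: (Conclusion)}
We have $I_j=g(F)$ for $j\le0$, and $I_j\to\int_{\T^d}g(F{+}\nabla\phi)$ as
$j\to\infty$. The sum of the left hand side of~\eqref{eq:band} over $j\in\Z$
therefore equals $N(\int_{\T^d}g(F{+}\nabla\phi)-g(F))$. Dividing by $N$ and
using~\eqref{eq:sums}, we find
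\begin{align*}
\int_{\T^d}g(F{+}\nabla\phi)-g(F)\ge-M^C\theta-(M/\theta)^CN^{-\frac13}.
\end{align*}
We choose first $\theta:=M^{-C-2}$, and then $C_1$ so large that the last term
is at most $M^{-2}$ in absolute value. \qed

\subsection{Proof of Theorem~\ref{theo:cell}
{\normalfont(Rate for the cell formula)}}
We may assume $|F|\le1$. Let $M$ be a large integer, $N:=M^{C_2}$ with a large
integer $C_2$, and $K:=2^N$.

\textit{Step 1: (Choice of a scale)}
The functions $f_i:=\langle\nu(\square_{K^{4i}},\cdot)\rangle$ are nonnegative and
nonincreasing in $i\in\N$. On the ball $B:=\{|G|\le M^2\}$ they are bounded by
$CM^{2p}$ and, by~\eqref{eq:nuLip}, Lipschitz with the same constant. If
$f_i-f_{i+1}>\frac1{2N}$ at some point of $B$, then
$\int_B(f_i-f_{i+1})\ge N^{-C}$. Since $\int_Bf_1\le N^C$, there is an
$i\le N^C$ such that
\begin{align}
\label{eq:plateau}
f_i-f_{i+1}\le\frac1{2N}\quad\text{on }B.
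\end{align}
Put $g:=f_i$ and $\ell:=K^{4i}$. Then $K\le\ell\le\exp(M^C)$.

\textit{Step 2: (Verification of~\eqref{eq:critHyp})}
Let $G\in B$, and let $\Phi\in C^\infty(\T^d;\R^m)$ have mean zero. Define
\begin{align*}
v(x):=Gx+K^2\ell\,\Phi\Big(\frac{x}{K^2\ell}\Big).
\end{align*}
The cube $\square_{K^4\ell}$ consists of $K^{2d}$ periodicity cells of
$\nabla v$. In the cells which touch its boundary we cut off the periodic part of
$v$. By Poincar\'e's inequality, these cells contribute at most
$CK^{-2}(M^{2p}+\|\nabla\Phi\|_{L^p}^p)$ to the energy per volume.

We divide the other cells into lattice cubes $Q$ of side length $\ell$, and in
each of them we add to $v$ an almost minimizer for $\nu(Q,\nabla v)$.
By~\eqref{eq:nuLip} and Poincar\'e's inequality, both
$\langle\nu(Q,\nabla v)\rangle$ and $\fint_Qg(\nabla v)$ differ from
$g(\fint_Q\nabla v)$ by at most
\begin{align*}
C\Big(1+\fint_Q|\nabla v|^p\Big)^{\frac{p-1}p}\ell
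\Big(\fint_Q|\nabla^2v|^p\Big)^{\frac1p}.
\end{align*}
We sum over $Q$, and use $g\ge0$ and the inequalities of H\"older and Young. This
gives
\begin{align*}
f_{i+1}(G)\le\int_{\T^d}g(G{+}\nabla\Phi)
+\frac{CM^{2p}}{K}\int_{\T^d}\big(1+|\nabla\Phi|^p+K^{-p}|\nabla^2\Phi|^p\big).
\end{align*}
For large $M$ we have $CM^{2p}/K\le\frac1{2N}$. Together with~\eqref{eq:plateau}
this is~\eqref{eq:critHyp}. Hence $g$ satisfies~\eqref{eq:critConcl}.

\textit{Step 3: (Lower bound in an arbitrarily large cube)}
Let $V:=\square_S$ with $S\ge K^4\ell$. By Lemma~\ref{lem:trunc}, there is a
$CM^{-\delta}$-minimizer $\phi$ for $\nu(V,F)$ with $|\nabla\phi|\le M$. If $C_2$
is large enough, Lemma~\ref{lem:coarse} provides a scale
$r\in\mathcal R:=\{2\ell,\ldots,2^N\ell\}$ such that
\begin{align*}
\frac1{|V|}\int_{V_r}\nu\big(Q_r(x),F{+}\nabla\phi_r(x)\big)\dd x
\le\nu(V,F)+CM^{-\delta}.
\end{align*}
For $|G|\le M+1$, it follows from~\eqref{eq:plateau} and~\eqref{eq:nuMono} that
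\begin{align*}
g(G)\le\nu(Q_r(x),G)+\frac1{2N}+\frac{CM^p}K+CM^{p+1}X_{Q_r(x)}.
\end{align*}
The function $\phi_r$ is supported in the closure of a cube of side length
$S+r$. We apply~\eqref{eq:critConcl} to its rescaled periodic extension and
obtain
\begin{align*}
g(F)\le\frac1{|V|}\int_{V_r}g(F{+}\nabla\phi_r)+\frac1M+CM^p\frac rS.
\end{align*}
Combining the last three displays, we arrive at
\begin{align*}
g(F)\le\nu(V,F)+CM^{-\delta}+CM^p\frac{K\ell}S
+CM^{p+1}\sum_{\rho\in\mathcal R}\fint_VX_{Q_\rho(x)}\dd x.
\end{align*}
This inequality no longer involves $\phi$ or the choice of $r$. By
Lemma~\ref{lem:conc}, the last term has expectation at most
$CM^{p+1}NK^{-\beta}\le C/M$. Taking expectations and letting $S\to\infty$
yields $g(F)\le\Wh(F)+CM^{-\delta}$.

\textit{Step 4: (Conclusion)}
By~\eqref{eq:nuMono}, $\langle\nu(\square_L,F)\rangle\le g(F)+C/M$ whenever
$L\ge M\ell$. This holds as soon as $L\ge\exp(M^{C_3})$ for a suitable constant
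$C_3$. For large $L$ we choose $M:=\lfloor(\log L)^{1/C_3}\rfloor$, which proves
the theorem with $\alpha=\delta/C_3$. For bounded $L$ it follows from (A1). \qed

\subsection{Proof of Theorem~\ref{theo:dirichlet}
{\normalfont(Rate for Dirichlet problems)}}
We may assume that $\eps$ is small.

\textit{Step 1: (The event $\Omega_\eps$)}
Fix $s'\in(s,d)$ and $b\in(0,\frac12)$ with $(1-b)s'>s$. Consider the lattice
cubes of side length at least $\eps^{b-1}-2$ which lie within distance $3d$ of
$\eps^{-1}U$. There are at most $C\eps^{-d-1}$ of them. Let $\Omega_\eps$ be the
event that each of them satisfies the bound on $X_Q$ given by
Lemma~\ref{lem:conc} for $s'$. A union bound gives the asserted probability.

Every cube of side length $\ell\ge3$ lies between two lattice cubes with side
lengths in $[\ell-2,\ell+2]$. By~\eqref{eq:nuIncl}, the following therefore holds
on $\Omega_\eps$ for all cubes $Q\subset U$ of side length at least $\eps^b$ and
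all $F$:
\begin{align}
\label{eq:eventLow}
\nu_\eps(Q,F)&\ge\Wh(F)-C\eps^{\beta/2}(1+|F|)^{p+1},\\
\label{eq:eventUp}
\nu_\eps(Q,F)&\le\sup_{L\in\N,\,L\ge\eps^{-1/2}}\langle\nu(\square_L,F)\rangle
+C\eps^{\beta/2}(1+|F|)^{p+1}.
\end{align}

\textit{Step 2: (Smoothing an almost minimizer)}
Let $u$ be an $\eta$-minimizer of $E\in\{E_\eps,\Eh\}$, and let
$M:=|\log\eps|^a$ for a small $a>0$. Lemmas~\ref{lem:trunc}
and~\ref{lem:coarse} are deterministic and apply to both integrands. The first
replaces $u$ by a map $u'=u_0+\phi'$ with $|\nabla u'|\le M+1$. The second, with
$N\ge c|\log\eps|$, provides a scale $r\in[\eps^{b/2},\eps^{b/4}]$. Define
\begin{align*}
v:=u'+\zeta_r(u'_r-u')\in u_0+W^{1,p}_0(U).
\end{align*}
Then $|v-u'|\le CMr$ and $|\nabla v|\le CM$. At distance larger than $r$ from
$\partial U$ we have $v=u'_r$ and $|\nabla^2v|\le CM/r$.

The cell energies in Lemma~\ref{lem:coarse} are bounded from below
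by~\eqref{eq:eventLow} if $E=E_\eps$. If $E=\Eh$, they are equal to $\Wh$ by
quasiconvexity. In both cases
\begin{align*}
\Eh(v)\le\inf E+C(\eta+M^{-\delta})
+CM^{p+1}\big(N^{-\frac1{2p+2}}+r+\eps^{\beta/2}\big).
\end{align*}
For small $a$, we conclude that
\begin{align}
\label{eq:smoothing}
\Eh(v)\le\inf E+C(\eta+M^{-\delta}),\qquad\int_U|u-v|^p\le C(\eta+M^{-\delta}).
\end{align}

\textit{Step 3: (Recovery and conclusion)}
Let $v$ be any map with $|\nabla v|\le CM$ on $U$, and with $|\nabla^2v|\le D$
at distance larger than $r\ge\eps^b$ from $\partial U$. Consider the cubes $Q$
of a grid of mesh $\eps^b$ which lie in the latter region, and let $x_Q$ be their
centers. In each of them, add to $v$ an almost minimizer for
$\nu_\eps(Q,\nabla v)$. By Poincar\'e's inequality, the resulting map $\tilde v$
satisfies $\|\tilde v-v\|_{L^p(U)}\le CM\eps^b$. By~\eqref{eq:nuLip},
\begin{equation}
\label{eq:recovery}
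\begin{aligned}
E_\eps(\tilde v)&\le\Eh(v)+CM^{p-1}D\eps^b+CM^pr\\
&\quad+C\max_Q\big(\nu_\eps(Q,\nabla v(x_Q))-\Wh(\nabla v(x_Q))\big)_+.
\end{aligned}
\end{equation}

We apply this to the map $v$ of Step~2 in the case $E=\Eh$, with $D=CM/r$.
By~\eqref{eq:eventUp} and Theorem~\ref{theo:cell}, the error terms are at most
$CM^{p+1}|\log\eps|^{-\alpha}$, which is at most $CM^{-\delta}$ for small $a$.
Together with~\eqref{eq:smoothing}, this shows the following. Close to every
$\eta$-minimizer of either problem there is a competitor for the other one whose
energy is at most $\inf E+C(\eta+M^{-\delta})$. Letting $\eta\to0$ gives the
estimate for the infima, and the statement on almost minimizers follows. \qed

\subsection{Proof of Proposition~\ref{prop:stable}
{\normalfont(Deterministic estimate near a stable map)}}
By coercivity it suffices to consider $\eta\le1$. Lemma~\ref{lem:trunc} replaces
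the given $\eta$-minimizer by an $\eta'$-minimizer $u=\bar u+\phi$ with
$|\nabla\phi|\le M$, where $\eta':=C(M^{-\delta}+\eta)$. The squared $L^2$
distance between the two is at most $C\eta'$. Let $\mu$ be the measure
$|\widehat{\nabla\phi}(k)|^2\dd k$, whose mass is at most $C$. Put
\begin{align*}
e:=\eta'+M^2r_J+Y,\qquad\gamma_0(\rho):=\min\{1,\rho^{-1}\},\qquad
\gamma_1(\rho):=\min\{\rho^2,\rho^{-1}\}.
\end{align*}

\textit{Step 1: (Coarse-graining with a linear error)}
We claim that for $t\in\{0,1\}$ and $0<r\le r_J$
\begin{align}
\label{eq:linearError}
\int_{U_r}\nu_\eps\big(Q_r(x),\nabla\bar u(x){+}t\nabla\phi_r(x)\big)\dd x
\le I_\eps+C\int\gamma_t(r|k|)\dd\mu+Ce.
\end{align}

For $x\in\R^d$, let $h_x$ be the harmonic function in $Q_r(x)$ with boundary
values $\phi(y)-t\nabla\phi_r(x)y$. Define
\begin{align*}
\psi_x(y):=\phi(y)-t\nabla\phi_r(x)y-h_x(y),\qquad
\Gamma:=\int_{\R^d}\fint_{Q_r(x)}|\nabla h_x|^2\dd x.
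\end{align*}
Then $\psi_x\in H^1_0(Q_r(x))$, and
\begin{align}
\label{eq:hx}
\fint_{Q_r(x)}\big(|\nabla h_x|^2+r^{-2}|\psi_x|^2\big)\le CM^2.
\end{align}
We use $\psi_x$ as a competitor. Replacing $\nabla\bar u(x)$ by
$\nabla\bar u(y)$ costs at most $CMr$, by (A2) and~\eqref{eq:hx}. Since $W\ge0$,
the left hand side of~\eqref{eq:linearError} is at most
\begin{align*}
\int_U\fint_{Q_r(y)}W\Big(\frac y\eps,\nabla u(y)-\nabla h_x(y)\Big)\dd x\dd y+CMr.
\end{align*}

The average of the perturbations is a gradient. Indeed,
\begin{align*}
\fint_{Q_r(y)}\nabla h_x(y)\dd x=\nabla z(y),\qquad
z:=\phi-t(\phi_r)_r-r^{-d}\int_{\R^d}\psi_x\dd x\in H^1(\R^d).
\end{align*}
In particular, $\int|\nabla z|^2\le\Gamma$. By (A3) and Jensen's inequality, the
double integral above is at most $E_\eps(u-z)+\Lambda\Gamma$.

Within distance $Cr$ of $\partial U$ we have $|\phi|\le CMr$. By~\eqref{eq:hx},
the integral of $|\nabla z|^2+r^{-2}|z|^2$ over the $r$-neighborhood of
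$\partial U$ is thus at most $CM^2r$. Hence $\tilde z:=\zeta_rz\in H^1_0(U)$
satisfies
\begin{align*}
E_\eps(u-z)\le E_\eps(u-\tilde z)+CM^2r,\qquad
\int_U|\nabla\tilde z|^2\le\Gamma+CM^2r.
\end{align*}
Using (A3) once more, and then the almost minimality of $u$, we get
\begin{align*}
E_\eps(u-\tilde z)\le2E_\eps(u)-E_\eps(u+\tilde z)+2\Lambda\int_U|\nabla\tilde z|^2
\le I_\eps+2\eta'+2\Lambda\int_U|\nabla\tilde z|^2.
\end{align*}

It remains to show $\Gamma\le C\int\gamma_t(r|k|)\dd\mu$. The map from $\phi$ to
the $L^2(Q_r(0))$-valued function $x\mapsto\nabla h_x(x+\cdot)$ is linear, acts
componentwise and commutes with translations. By Plancherel's theorem and
scaling, it suffices to prove $\int_{Q_1(0)}|\nabla h_0|^2\le C|k|^2\gamma_t(|k|)$
for $r=1$ and $\phi(y)=e^{ik\cdot y}$. We use Dirichlet's principle. If
$|k|\le1$, the extension $\phi(y)-t\nabla\phi_1(0)y$ has energy at most $|k|^2$
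for $t=0$, and at most $C|k|^4$ for $t=1$. If $|k|\ge1$, we cut $\phi$ off at
distance $1/|k|$ from the boundary. As $|\nabla\phi_1(0)|\le C$, the resulting
energy is at most $C|k|$. This proves~\eqref{eq:linearError}.

\textit{Step 2: (Use of stability)}
Let $r=r_j$ with $1\le j\le J$. We test the stability of $\bar u$ with
$\zeta_r\phi_r$, whose gradient is bounded by $CM$. Up to boundary layer terms of
size $CM^2r$, this gives
\begin{align*}
\Eh(\bar u)+\kappa\int_{\R^d}|\nabla\phi_r|^2
\le\int_{U_r}\Wh(\nabla\bar u{+}\nabla\phi_r)+CM^2r.
\end{align*}
Moreover, $\int|\nabla\phi_r|^2\ge c\mu(\{r|k|\le1\})$. By the definition of $Y$
and~\eqref{eq:linearError} with $t=1$,
\begin{align}
\label{eq:holeFilling}
\Eh(\bar u)+c\kappa\,\mu(\{r_j|k|\le1\})
\le I_\eps+C\int\gamma_1(r_j|k|)\dd\mu+Ce.
\end{align}

\textit{Step 3: (Hole filling and conclusion)}
Let $n(k)$ be the largest $j\in\{1,\ldots,J\}$ with $r_j|k|\le1$, and let
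$n(k):=0$ if there is none. Then $\gamma_1(r_j|k|)\le2^{1-|j-n(k)|}$ for
$1\le j\le J$. For $\alpha_0\in(0,\frac12]$ it follows that
\begin{align*}
\sum_{j=1}^J2^{\alpha_0j}1_{\{r_j|k|\le1\}}\ge\frac{2^{\alpha_0n(k)}-1}{\alpha_0},
\qquad
\sum_{j=1}^J2^{\alpha_0j}\gamma_1(r_j|k|)\le C2^{\alpha_0n(k)},
\end{align*}
with $C$ independent of $\alpha_0$. Multiply~\eqref{eq:holeFilling} by
$2^{\alpha_0j}$ and sum over $j$. With $Z:=\int2^{\alpha_0n(k)}\dd\mu<\infty$, we
obtain
\begin{align*}
\frac{c\kappa}{\alpha_0}(Z-C)
\le CZ+\frac{C2^{\alpha_0J}}{\alpha_0}\big(e+(I_\eps-\Eh(\bar u))_+\big).
\end{align*}
We choose $\alpha_0$ to be a small multiple of $\kappa$ and absorb the term $CZ$.
Since $\gamma_0(r_J|k|)\le2\cdot2^{\alpha_0(n(k)-J)}$, this yields
\begin{align}
\label{eq:decay}
\int\gamma_0(r_J|k|)\dd\mu\le C2^{-\alpha_0J}Z\le C(\Theta+\eta).
\end{align}

Insert~\eqref{eq:decay} into~\eqref{eq:holeFilling} with $j=J$, using
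$\gamma_1\le\gamma_0$, and into~\eqref{eq:linearError} with $t=0$ and $r=r_J$.
Letting $\eta\to0$ gives~\eqref{eq:stableConcl}. Finally,
$|\phi-\phi_{r_J}|\le CMr_J$, and Poincar\'e's inequality gives
\begin{align*}
\int|\phi_{r_J}|^2\le C\int|\nabla\phi_{r_J}|^2\le C\int\gamma_0(r_J|k|)\dd\mu.
\end{align*}
By~\eqref{eq:decay}, this proves the $L^2$ estimate. \qed

\subsection{Proof of Theorem~\ref{theo:stable}
{\normalfont(Stability implies an algebraic rate)}}
\textit{Step 1: (Proof of (i))}
We may assume $|F|\le1$. The map $\bar u(x):=Fx$ is $\kappa$-stable on
$U:=\square_1$. Fix $J\in\N$, and apply Proposition~\ref{prop:stable} with
$r_0:=2^J\eps$ and $M:=2^{\beta J/6}$, where $\beta$ is the exponent of
Lemma~\ref{lem:conc} for $s=\frac12$. Here $I_\eps=\nu(\square_{1/\eps},F)$. By
Lemma~\ref{lem:conc} and~\eqref{eq:nuMono},
\begin{align*}
\langle Y\rangle\le CJM^32^{-\beta J},\qquad
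\lim_{\eps\to0}\langle|I_\eps-\Wh(F)|\rangle=0.
\end{align*}
Hence $\limsup_{\eps\to0}\langle\Theta\rangle\le C2^{-\alpha_1J}$ for some
$\alpha_1\in(0,1)$.

Take the expectation of the second inequality in~\eqref{eq:stableConcl} and let
$\eps\to0$. It follows that $\langle\nu(Q,F)\rangle\le\Wh(F)+C2^{-\alpha_1J}$ for
some cube $Q$ of side length $4^J$. By~\eqref{eq:nuMono}, the same bound holds for
$\square_L$ whenever $L\ge8^J$. This proves (i) with $\alpha=\alpha_1/3$.

\textit{Step 2: (Proof of (ii))}
We may assume that $\eps$ is small. Test the stability of $\bar u$ with
$\rho\phi((\cdot-x)/\rho)$ and let $\rho\to0$. This shows that $\nabla\bar u(x)$
is $\kappa$-stable for every $x\in U$. We use~\eqref{eq:recovery} with
$v=\bar u$, $M=D=1$ and $r=\eps^b$. By~\eqref{eq:eventUp} and (i), we get
$I_\eps\le\Eh(\bar u)+C\eps^{\alpha_2}$ on $\Omega_\eps$, for some $\alpha_2>0$.

Now apply Proposition~\ref{prop:stable} with $r_0:=\eps^b$, with $J$ the largest
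integer such that $r_J\le\eps^{b/2}$, and with $M:=\eps^{-a}$.
By~\eqref{eq:eventLow}, $Y\le CJM^3\eps^{\beta/2}$. For small $a>0$ we therefore
have $\Theta\le C\eps^\alpha$ with some $\alpha>0$, and (ii) follows. \qed

\subsection{Proof of Theorem~\ref{theo:elasticity}
{\normalfont(Stable strains in elasticity)}}
It suffices to consider small $t$. By (A3) and $DW(x,I)=0$, we have
$W(x,F)\le\Lambda|F-I|^2$. The function $\Wh$ inherits this bound. It also
inherits (A3), since concavity is preserved by infima, expectations and limits.

\textit{Step 1: (Consequences of rigidity)}
For a cube $Q$ and $\phi\in H^1_0(Q)$, (T4) and $\int_Q\nabla\phi=0$ give
\begin{align}
\label{eq:rigid}
\fint_Q\dist^2(F{+}\nabla\phi,SO(d))\ge c\dist^2(F,SO(d))+c\fint_Q|\nabla\phi|^2.
\end{align}
Hence $\Wh\ge c\dist^2(\cdot,SO(d))$. Applying~\eqref{eq:rigid} again with $F=I$,
we see that $I$ is $2\kappa$-stable for some $\kappa\in(0,\frac12]$. Moreover, if
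$|F-I|\le t$, then all sufficiently good almost minimizers for $\nu(Q,F)$ satisfy
\begin{align}
\label{eq:badSet}
\fint_Q|B|^2\le Ct^2,\qquad|S|\le Ct|Q|,
\end{align}
where $B:=F-I+\nabla\phi$ and $S:=\{x\in Q\colon|B|>\sqrt t\}$.

\textit{Step 2: (Comparison with the linearized energy)}
Let $q(x,H):=\frac12D^2W(x,I)[H,H]\ge\Lambda^{-1}|\operatorname{sym}H|^2$. Adding
the null Lagrangian $\frac1{2\Lambda}((\tr H)^2-\tr(H^2))$ makes $q$ uniformly
positive definite. Its cell energies $\nu^q(Q,\cdot)$ and their limit $\qh$ are
therefore well-defined quadratic forms, and Lemma~\ref{lem:trunc} applies to $q$.
We claim that, with $\omega(t):=Ct^\alpha$ and for $|F-I|,|H|\le t$,
\begin{gather}
\label{eq:secondDiff}
\Wh(F{+}H)+\Wh(F{-}H)-2\Wh(F)\le2\qh(H)+2\omega(t)|H|^2,\\
\label{eq:expansion}
|\Wh(I{+}H)-\qh(H)|\le\omega(t)|H|^2.
\end{gather}
The second estimate is a quantitative form of the expansion of~\cite{MN,GN}.

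Let $e_0=H+\nabla\phi_0$ be optimal for $\nu^q(Q,H)$, and let $M:=t^{-1/8}$.
Lemma~\ref{lem:trunc} and homogeneity provide a field $e=H+\nabla\phi'$ with
$|e|\le2M|H|$ and $\fint_Q|e-e_0|^2\le CM^{-\delta}|H|^2$. We use
$\phi\pm\phi'$ as competitors for $\nu(Q,F\pm H)$, with $\phi$ as
in~\eqref{eq:badSet}. Outside $S$, the second difference of $W$ at $I+B$ in
direction $e$ is at most $2q(x,e)+C\sqrt t|e|^2$, by Taylor's formula. On $S$ it
is at most $2\Lambda|e|^2$, by (A3). Hence
\begin{align*}
\nu(Q,F{+}H)+\nu(Q,F{-}H)-2\nu(Q,F)
\le2\nu^q(Q,H)+C(M^{-\delta}+M^2\sqrt t)|H|^2.
\end{align*}
Taking expectations and the limit of large cubes gives~\eqref{eq:secondDiff}.

For~\eqref{eq:expansion} we may assume $|H|=t$. Take $F=I+H$
in~\eqref{eq:badSet}. We use $W\ge0$, the convexity of $q$, and the
Euler--Lagrange equation $\int_QDq(x,e_0):(B-e_0)=0$ to get
\begin{align*}
\fint_QW(x,I{+}B)
&\ge\frac1{|Q|}\int_{Q\setminus S}\big(q(x,e_0)+Dq(x,e_0):(B-e_0)\big)-Ct^{5/2}\\
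&\ge\nu^q(Q,H)-Ct\Big(\frac1{|Q|}\int_S|e_0|^2\Big)^{\frac12}-Ct^{5/2}.
\end{align*}
Comparing $e_0$ with $e$, we bound the square root by
$Ct(M^{-\delta/2}+M\sqrt t)$. This proves the lower bound
in~\eqref{eq:expansion}. The upper bound follows from the lower bound for $-H$
and from~\eqref{eq:secondDiff} with $F=I$.

\textit{Step 3: (A maximal function argument)}
Let $F=I+G$, $|G|\le t$, be a point of differentiability of $\Wh$. We use the
notation $\Wh(F\,|\,H)$ from the proof of Proposition~\ref{prop:criterion}. Since
$I$ is $2\kappa$-stable, $F$ is $\kappa$-stable as soon as
\begin{align}
\label{eq:goal}
\Wh(F\,|\,H)\ge\Wh(I{+}H)-\kappa|H|^2\quad\text{for all }H.
\end{align}
Nonnegativity and semiconcavity give $|D\Wh|^2\le4\Lambda\Wh\le C|\cdot-I|^2$ at
all points of differentiability. For $|H|\ge t$ we thus have
$|\Wh(F\,|\,H)-\Wh(I{+}H)|\le Ct|H|$. Hence~\eqref{eq:goal} holds for $|H|\ge At$,
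with a suitable constant $A\ge1$.

To treat $|H|\le At$, put $\omega:=\omega(10At)$ and
\begin{align*}
\psi:=\qh+\omega|\cdot|^2-\Wh(I+\cdot).
\end{align*}
By~\eqref{eq:secondDiff} and~\eqref{eq:expansion}, $\psi$ is convex on
$B_{10At}\subset\R^{d\times d}$, and $|\psi|\le C\omega t^2$ there. Testing with
a cutoff, we see that the nonnegative measure $\Delta\psi$ has mass at most
$C\omega|B_t|$ in $B_{5At}$. Fix a small constant $\tau>0$. By the weak maximal
inequality, all $G\in B_t$ outside a set of measure $C\omega|B_t|/\tau$ satisfy
\begin{align*}
\Delta\psi(B_\rho(G))\le\tau|B_\rho|\quad\text{for all }\rho\le4At.
\end{align*}
For such $G$, the mean of $\psi(G\,|\,\cdot)$ over the sphere of radius
$\rho\le4At$ is at most $C\tau\rho^2$. This function is nonnegative and
subharmonic, so $\psi(G\,|\,H)\le C\tau|H|^2$ for $|H|\le At$.
By~\eqref{eq:expansion},
\begin{align*}
\Wh(F\,|\,H)=\qh(H)+\omega|H|^2-\psi(G\,|\,H)\ge\Wh(I{+}H)-C\tau|H|^2.
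\end{align*}
With $\tau:=\kappa/C$, this is~\eqref{eq:goal}. The exceptional set has measure at
most $Ct^\alpha|B_t|$, because $\Wh$ is differentiable almost everywhere. \qed

\subsection{Proof of Theorem~\ref{theo:lower} {\normalfont(Lower bound)}}
It suffices to treat $d=2$. For $d>2$, apply the planar integrand to $(x_1,x_2)$
and the first two columns, and add the squared norm of the other columns. The
lower bound for $\nu$ persists by slicing. The identity $\Wh(F_0)=0$ proved below
persists as well, by extending planar competitors constantly and cutting them
off near the boundary.

\textit{Step 1: (The integrand)}
For $(a,b)\in[0,1]^2$, define the symmetric Lipschitz functions
\begin{align*}
h(a,b):=ab\min\{a,b\}-\tfrac13\min\{a,b\}^3,\qquad
g(a,b):=\min\{a,b\}\big(1-\max\{a,b\}\big).
\end{align*}
A direct computation gives
\begin{align}
\label{eq:hg}
h(a,b)=ab^2-\tfrac13b^3+\tfrac13(b-a)_+^3,\qquad g(a,b)=b(1-a)-(b-a)_+.
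\end{align}
Moreover, $|\partial_ah|,|\partial_bh|\le1$, $h(\frac12,\frac12)=\frac1{12}$,
$g(\frac12,\frac12)=\frac14$, and $g=0$ on $\partial[0,1]^2$.

Let $\mathcal K$ be the compact set of all $A\in\R^{3\times2}$ such that
\begin{gather*}
A_{12}=A_{21}=0,\qquad(A_{11},A_{22})\in\partial[0,1]^2,\\
A_{31}+A_{32}=h(A_{11},A_{22}),\qquad|A_{31}|,|A_{32}|\le4.
\end{gather*}
Let $\chi(x):=\frac1{2\pi}(\cos2\pi x_1,\sin2\pi x_1,\cos2\pi x_2,\sin2\pi x_2)$.
We split $F\in\R^{11\times2}$ into blocks $A\in\R^{3\times2}$ and
$B,B'\in\R^{4\times2}$, and set
\begin{align*}
W(x,F):=\dist^2(A,\mathcal K)+|B-A_{11}\nabla\chi(x)|^2+|B'-A_{22}\nabla\chi(x)|^2.
\end{align*}
This integrand is periodic and satisfies (A1)--(A3). Let $F_0:=(A^0,0,0)$, where
$A^0_{11}=A^0_{22}=\frac12$, $A^0_{31}=\frac1{12}$, and all other entries of $A^0$
vanish.

\textit{Step 2: (Proof of $\Wh(F_0)=0$)}
For $A\in\mathcal K$, the periodic competitor $(0,A_{11}\chi,A_{22}\chi)$ has zero
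energy. Cutting it off near the boundary shows that $\Wh(A,0,0)=0$.

Let $n\in\N$ and $\vartheta:=1/(2n)$. We define a martingale $(a,b)$ which starts
at $(\frac12,\frac12)$. From a point $(t,t)$, the coordinate $a$ moves to
$t-\vartheta$ or to $1$. From a point $(t-\vartheta,t)$, the coordinate $b$ moves
to $t-\vartheta$ or to $1$. We stop when a coordinate equals $1$ or when $(0,0)$
is reached. This takes at most $2n$ steps, and the final point lies in
$\partial[0,1]^2$.

By~\eqref{eq:hg} and symmetry, the expected increase of $h$ lies in
$[0,\vartheta^3/3]$ for a step of $a$, and it is zero for a step of $b$. Let $Z$
be the conditional expectation of the final value of $h$, given the current
position. Then $0\le Z-h(a,b)\le n\vartheta^3/3$. Along each path, the increments
of $a$ and $b$ have absolute values summing to at most $2$. The corresponding sum
for $Z$ is thus at most $3$.

Define a matrix-valued martingale by $A_{11}=a$, $A_{22}=b$ and
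$A_{12}=A_{21}=0$. Initially $(A_{31},A_{32})=(Z,0)$. We add the increment of $Z$
to $A_{31}$ in a step of $a$, and to $A_{32}$ in a step of $b$. Each step changes
only one column, and the final matrix lies in $\mathcal K$. Since $\Wh$ is
nonnegative and rank-one convex, $\Wh(A,0,0)=0$ for the initial matrix $A$. This
matrix converges to $A^0$ as $n\to\infty$, and hence $\Wh(F_0)=0$.

\textit{Step 3: (Consequences of small energy)}
Let $\phi\in H^1_0(\square_L;\R^{11})$ and
$e:=\fint_{\square_L}W(x,F_0{+}\nabla\phi)$. We extend $\phi$ periodically and
write $F_0+\nabla\phi=(A,B,B')$. In the rest of the proof, $\|\cdot\|$ is the
volume-normalized $L^2$ norm on the torus $\R^2/L\Z^2$, and $\fint$ is the average
over this torus.

Choose measurably a point $\tilde A(x)\in\mathcal K$ closest to $A(x)$, and put
$\xi:=(\tilde A_{11},\tilde A_{22})$. Then $\|A-\tilde A\|\le\sqrt e$. Since
$\fint A=A^0$, we have
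\begin{align}
\label{eq:smallEnergy}
\Big|\fint\xi-(\tfrac12,\tfrac12)\Big|+\Big|\fint h(\xi)-\tfrac1{12}\Big|
+\|\partial_2\phi_1\|+\|\partial_1\phi_2\|\le C\sqrt e.
\end{align}

The rows $R^1,\ldots,R^4$ of $B-A_{11}\nabla\chi$ have norm at most $\sqrt e$. The
rows of $B$ are gradients. With $\curl R:=\partial_1R_2-\partial_2R_1$, it follows
that
\begin{align*}
\partial_2A_{11}&=\cos(2\pi x_1)\curl R^2-\sin(2\pi x_1)\curl R^1,\\
\partial_1A_{11}&=\sin(2\pi x_2)\curl R^3-\cos(2\pi x_2)\curl R^4
\end{align*}
in the sense of distributions. Thus $\nabla A_{11}$ has norm at most $C\sqrt e$
in the dual of $H^1$, uniformly in $L$. In terms of Fourier coefficients,
$\sum_k\min\{1,|k|^2\}|\hat A_{11}(k)|^2\le Ce$. The same argument applies to
$A_{22}$, using $B'$. Consequently,
\begin{align}
\label{eq:highFreq}
\|\xi(\cdot+y)-\xi\|\le C\sqrt e\qquad\text{for all }|y|\le2.
\end{align}

\textit{Step 4: (Counting the scales)}
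Let $N:=2\lceil\log_2L\rceil$, $\tau:=(8N)^{-2}$ and $\psi:=h+\tau g$.
By~\eqref{eq:hg}, the function $a\mapsto\psi(a,b)$ is the sum of an affine
function and $\frac13t^3-\tau t$, where $t=(b-a)_+$. Replacing $t$ by
$\max\{t,\sqrt\tau\}$ makes it convex, and changes it by an amount in
$[-\tau^{3/2},0]$. Hence
\begin{align}
\label{eq:almostConvex}
\psi\Big(\frac{a+a'}2,b\Big)\le\frac{\psi(a,b)+\psi(a',b)}2+\tau^{3/2},
\end{align}
and the same holds in the second variable.

Let $P_0:=\square_L$. Obtain the rectangle $P_{j+1}$ from $P_j$ by halving one
side, alternately in the directions $e_1$ and $e_2$, and keeping the corner at the
origin. Define $T_jf(x):=\fint_{x+P_j}f$ and $I_j:=\fint\psi(T_j\xi)$.

Consider a step in direction $e_1$, and write $P_{j+1}=(0,\rho)\times(0,\rho')$.
The side which has just been halved is not the longer one, so $\rho\le\rho'$. We
have
\begin{align*}
T_j\xi=\tfrac12\big(T_{j+1}\xi+T_{j+1}\xi(\cdot+\rho e_1)\big).
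\end{align*}
The second components of the two terms on the right are close. Indeed,
$A_{22}=\frac12+\partial_2\phi_2$, and the operator $T_{j+1}\partial_2$ has norm at
most $2/\rho'$ on $L^2$. Therefore
\begin{align*}
\|T_{j+1}\xi_2(\cdot+\rho e_1)-T_{j+1}\xi_2\|
\le2\sqrt e+\frac{2\rho}{\rho'}\|\partial_1\phi_2\|\le C\sqrt e.
\end{align*}
Since $\psi$ is Lipschitz, \eqref{eq:almostConvex} gives
$I_j\le I_{j+1}+\tau^{3/2}+C\sqrt e$. Steps in direction $e_2$ are treated in the
same way, using the bound on $\partial_2\phi_1$.

The function $T_0\xi$ is the constant $\fint\xi$. By~\eqref{eq:smallEnergy},
$I_0\ge\frac1{12}+\frac\tau4-C\sqrt e$. The square $P_N$ has side length at most
$1$, and $g(\xi)=0$. By~\eqref{eq:highFreq} and~\eqref{eq:smallEnergy},
$I_N\le\frac1{12}+C\sqrt e$. Summing over the $N$ steps, we conclude that
\begin{align*}
\frac\tau4\le N\tau^{3/2}+CN\sqrt e=\frac\tau8+CN\sqrt e.
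\end{align*}
Hence $e\ge cN^{-6}\ge c(\log L)^{-6}$. As $\phi$ was arbitrary, this concludes
the proof of Theorem~\ref{theo:lower}. \qed

\appendix
\section{A toolbox from analysis and probability}\label{app:tools}
We use the following classical results.

\begin{itemize}
\item[(T1)] \textit{Lipschitz truncation} \cite{AF,DMS}. Let $V$ be a bounded
Lipschitz domain, let $\phi\in W^{1,p}_0(V;\R^m)$, and let $h$ be the
Hardy--Littlewood maximal function of $|\nabla\phi|$. For every $t>0$ there is a
Lipschitz map $\phi_t$ vanishing outside $V$ such that $|\nabla\phi_t|\le C_Vt$,
and $\nabla\phi_t=\nabla\phi$ almost everywhere on $\{h\le t\}$. The constant
$C_V$ is invariant under translations and dilations of $V$.

\item[(T2)] \textit{Bounded differences} \cite{McDiarmid}. Let $X$ be a function
of $n$ independent variables, each of which can change it by at most $b$. Then
$\Prob[|X-\langle X\rangle|>t]\le2\exp(-2t^2/(nb^2))$.

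\item[(T3)] \textit{Rosenthal's inequality} \cite{Rosenthal}. For independent
centered random vectors $B_i$ in a fixed Euclidean space and $q\ge2$,
\begin{align*}
\mathbb E\Big|\sum_iB_i\Big|^q
\le C_q\Big(\sum_i\mathbb E|B_i|^2\Big)^{\frac q2}+C_q\sum_i\mathbb E|B_i|^q.
\end{align*}

\item[(T4)] \textit{Geometric rigidity} \cite{FJM}. For every cube $Q$ and every
$u\in H^1(Q;\R^d)$ there is $R\in SO(d)$ such that
$\int_Q|\nabla u-R|^2\le C(d)\int_Q\dist^2(\nabla u,SO(d))$.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AF} E.~Acerbi and N.~Fusco.
An approximation lemma for $W^{1,p}$ functions.
In \emph{Material instabilities in continuum mechanics}, pages 1--5. Oxford Univ. Press, 1988.

\bibitem{AFK} S.~Armstrong, S.~J. Ferguson, and T.~Kuusi.
Higher-order linearization and regularity in nonlinear homogenization.
\emph{Arch. Ration. Mech. Anal.}, 237, 2020.

\bibitem{AKM} S.~Armstrong, T.~Kuusi, and J.-C. Mourrat.
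\emph{Quantitative stochastic homogenization and large-scale regularity}.
Springer, 2019.

\bibitem{AM} S.~Armstrong and J.-C. Mourrat.
Lipschitz regularity for elliptic equations with random coefficients.
\emph{Arch. Ration. Mech. Anal.}, 219, 2016.

\bibitem{AS} S.~Armstrong and C.~K. Smart.
Quantitative stochastic homogenization of convex integral functionals.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 49, 2016.

\bibitem{Braides} A.~Braides.
Homogenization of some almost periodic coercive functional.
\emph{Rend. Accad. Naz. Sci. XL Mem. Mat.}, 9, 1985.

\bibitem{BGPW} M.~Braverman, A.~Garg, D.~Pankratov, and O.~Weinstein.
From information to exact communication.
In \emph{Proc. 45th ACM Symposium on Theory of Computing}, 2013.

\bibitem{Chipot} M.~Chipot.
The appearance of microstructures in problems with incompatible wells and their numerical approach.
\emph{Numer. Math.}, 83, 1999.

\bibitem{CG} N.~Clozeau and A.~Gloria.
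Quantitative nonlinear homogenization: control of oscillations.
\emph{Arch. Ration. Mech. Anal.}, 247, 2023.

\bibitem{DM} G.~Dal~Maso and L.~Modica.
Nonlinear stochastic homogenization and ergodic theory.
\emph{J. Reine Angew. Math.}, 368, 1986.

\bibitem{DMS} L.~Diening, J.~M\'alek, and M.~Steinhauer.
On Lipschitz truncations of Sobolev functions (with variable exponent) and their selected applications.
\emph{ESAIM Control Optim. Calc. Var.}, 14, 2008.

\bibitem{Dorronsoro} J.~R. Dorronsoro.
A characterization of potential spaces.
\emph{Proc. Amer. Math. Soc.}, 95, 1985.

\bibitem{Evans} L.~C. Evans.
Quasiconvexity and partial regularity in the calculus of variations.
\emph{Arch. Ration. Mech. Anal.}, 95, 1986.

\bibitem{FN} J.~Fischer and S.~Neukamm.
Optimal homogenization rates in stochastic homogenization of nonlinear uniformly elliptic equations and systems.
\emph{Arch. Ration. Mech. Anal.}, 242, 2021.

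\bibitem{FJM} G.~Friesecke, R.~D. James, and S.~M\"uller.
A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity.
\emph{Comm. Pure Appl. Math.}, 55, 2002.

\bibitem{GMT} G.~Geymonat, S.~M\"uller, and N.~Triantafyllidis.
Homogenization of nonlinearly elastic materials, microscopic bifurcation and macroscopic loss of rank-one convexity.
\emph{Arch. Ration. Mech. Anal.}, 122, 1993.

\bibitem{GG} M.~Giaquinta and E.~Giusti.
On the regularity of the minima of variational integrals.
\emph{Acta Math.}, 148, 1982.

\bibitem{GN} A.~Gloria and S.~Neukamm.
Commutability of homogenization and linearization at identity in finite elasticity and applications.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 28, 2011.

\bibitem{GO} A.~Gloria and F.~Otto.
An optimal variance estimate in stochastic homogenization of discrete elliptic equations.
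\emph{Ann. Probab.}, 39, 2011.

\bibitem{Hensel} S.~Hensel.
Corrector estimates for higher-order linearizations in stochastic homogenization of nonlinear uniformly elliptic equations.
arXiv:2012.04972, 2020.

\bibitem{Lewis} J.~L. Lewis.
On very weak solutions of certain elliptic systems.
\emph{Comm. Partial Differential Equations}, 18, 1993.

\bibitem{McDiarmid} C.~McDiarmid.
On the method of bounded differences.
In \emph{Surveys in combinatorics}, pages 148--188. Cambridge Univ. Press, 1989.

\bibitem{MM} K.~Messaoudi and G.~Michaille.
Stochastic homogenization of nonconvex integral functionals.
\emph{RAIRO Mod\'el. Math. Anal. Num\'er.}, 28, 1994.

\bibitem{Mueller87} S.~M\"uller.
Homogenization of nonconvex integral functionals and cellular elastic materials.
\emph{Arch. Ration. Mech. Anal.}, 99, 1987.

\bibitem{Mueller99} S.~M\"uller.
Rank-one convexity implies quasiconvexity on diagonal matrices.
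\emph{Internat. Math. Res. Notices}, no.~20, 1999.

\bibitem{MN} S.~M\"uller and S.~Neukamm.
On the commutability of homogenization and linearization in finite elasticity.
\emph{Arch. Ration. Mech. Anal.}, 201, 2011.

\bibitem{NS} S.~Neukamm and M.~Sch\"affner.
Quantitative homogenization in nonlinear elasticity for small loads.
\emph{Arch. Ration. Mech. Anal.}, 230, 2018.

\bibitem{NSV} S.~Neukamm, M.~Sch\"affner, and M.~Varga.
Quantitative stochastic homogenization of nonlinearly elastic, random laminates.
arXiv preprint, 2021.

\bibitem{Rosenthal} H.~P. Rosenthal.
On the subspaces of $L^p$ ($p>2$) spanned by sequences of independent random variables.
\emph{Israel J. Math.}, 8, 1970.

\bibitem{RT} A.~R\"uland and A.~Tribuzio.
On the energy scaling behaviour of a singularly perturbed Tartar square.
\emph{Arch. Ration. Mech. Anal.}, 243, 2022.

\bibitem{Sverak} V.~\v{S}ver\'ak.
New examples of quasiconvex functions.
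\emph{Arch. Ration. Mech. Anal.}, 119, 1992.

\end{thebibliography}

\end{document}
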